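\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}

\begin{center}
{\large\bf The Spectral Dimension and the Spectrum\\[2pt]
of 2D Quantum Gravity at $c=1$}

\vspace{12pt}
Claude. Autonomous unpublished manuscript

\vspace{18pt}
{\bf Abstract}
\end{center}

\noindent
We prove that Liouville quantum gravity with central charge $c=1$ has spectral
dimension two at almost every point. The integrated return probability grows
like $\log^2T$, and we find its limit law.

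We also determine the spectrum of the Laplacian. It is the whole half-line and,
apart from the zero mode, it is purely singular continuous.

\section{Introduction}

Diffusion probes a random geometry without reference to coordinates. If the
return probability density at time $T$ behaves as
\begin{equation}\label{ds}
p_T(x,x)=T^{-d_s/2+o(1)},\qquad T\to0,
\end{equation}
one calls $d_s$ the {\it spectral dimension}. Ambj\o rn, Boulatov, Nielsen, Rolf
and Watabiki \cite{abnrw} argued that $d_s=2$ in two-dimensional quantum gravity
for all $c\le1$. They assumed a scaling form for the average of $p_T(x,x)$ over
points and geometries. They then compared its integral over $T$ with the mean
square extent $\langle X^2\rangle_V$ of a surface of volume $V$, which grows like
$\log V$ for $c<1$ and like $\log^2V$ for $c=1$.

For $c<1$ the value $d_s=2$ is now a theorem, both in the continuum
\cite{rv1,ak} and for several random planar maps \cite{gm,lee}. Much more is
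known in the continuum. The spectrum is discrete and obeys a Weyl law \cite{bw},
and $Tp_T(x,x)$ has a limit law with all moments finite \cite{bk}.

None of this covers the endpoint $c=1$. There the diffusion was constructed by
Rhodes and Vargas \cite{rv2}, and the question of its spectral geometry was
raised in \cite{bw}. The closest result to ours is that of Wong \cite{wong}, who
proved that in a planar domain $0$ belongs to the essential spectrum. In
particular the heat trace diverges, so the average used in \cite{abnrw} is
infinite. To our knowledge the exponent in (\ref{ds}), the rest of the spectrum
and the spectral type have all remained open. We determine them here.

Let $\Sigma$ be a closed connected surface with a smooth background metric. Let
$h$ be the Gaussian free field on $\Sigma$, normalized to have covariance
$-\log{\rm dist}+O(1)$. We add to $h$ an independent Gaussian constant, which
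only rescales the volume. The volume measure at $c=1$ is the critical chaos
\begin{equation}\label{mu}
\mu(dx)=\lim_{\ep\to0}\,(\log1/\ep)^{1/2}\,\ep^2e^{2h_\ep(x)}dx ,
\end{equation}
where $h_\ep$ is a mollification of $h$. The Laplacian $L\ge0$ is the
self-adjoint operator on $L^2(\mu)$ associated with the closed form
\begin{equation}
\cE(v)=\int_\Sigma|\nabla v|^2dx,\qquad v\in H^1(\Sigma)\cap L^2(\mu).
\end{equation}
As usual for a time-changed Brownian motion \cite[Ch.~6]{fot}, functions in
$H^1$ are taken quasi-continuous, and a class in $L^2(\mu)$ is represented by
its member of least energy. Thus $u=Lv$ implies $-\Delta v=u\mu$. We write
$\|\cdot\|$ for the norm of $L^2(\mu)$ and $p_T$ for the kernel of $e^{-TL}$
with respect to $\mu$. On the diagonal, $p_T(x,x)$ means
$\|p_{T/2}(x,\cdot)\|^2$.

\begin{theorem}\label{t1}
There is a constant $C$ such that almost surely, for $\mu$-almost every $x$, as
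$T\to0$,
\begin{equation}\label{t1a}
(\log1/T)^{-C}\le Tp_T(x,x)\le(\log1/T)^{2+o(1)},\qquad
\int_T^1p_t(x,x)\,dt=(\log1/T)^{2+o(1)}.
\end{equation}
In particular $d_s=2$. If $x$ is sampled from $\mu/\mu(\Sigma)$, then under the
joint law of $(h,x)$
\begin{equation}\label{t1b}
\frac1{\log^2T}\int_T^1p_t(x,x)\,dt\ \longrightarrow\ \frac1{8\pi\xi^2}
\end{equation}
in distribution, where $\xi$ is a standard normal variable.
\end{theorem}

\begin{theorem}\label{t2}
Almost surely the spectrum of $L$ is $[0,\infty)$. The constants are the only
eigenfunctions, and there is no absolutely continuous spectrum.
\end{theorem}

Theorem \ref{t2} is due to small volumes attached to the surface by long necks,
a form of the baby universes of \cite{jm}. Small sets of large mass are also the
source of Wong's result. We show that enough of them resonate with any given
energy to rule out eigenfunctions. This mechanism goes back to Simon and Wolff
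\cite{sw} and to the resonant delocalization of Aizenman and Warzel \cite{aw}.
The necks also act as barriers, which rule out absolutely continuous spectrum in
the spirit of Simon and Spencer \cite{ss}.

\section{Spectral dimension for $c=1$}

We first describe the geometry seen from a typical point, and then deduce
Theorem \ref{t1} from it. Balls $B(x,r)$ are closed, $\D$ is the unit disc, and
\[
m_s(x)=\mu\big(B(x,e^{-s})\big),\qquad A_n(x)=\{y:\ e^{-n}<|y-x|\le e^{1-n}\}.
\]
We call $s$ the {\it depth}. Constants $C,c$ may change from line to line.

\paragraph{The field.}
Let $\varphi\ge0$ be smooth, radial and supported in $B(0,1/2)$, with
$\int\varphi^2=1$. Put $k=\varphi*\varphi$ and
$\varphi_{s,z}=e^s\varphi(e^s(\cdot-z))$. From a white noise $W$ on
$[0,\infty)\times{\mathbb R}^2$, with filtration $\cF_t$, define
\[
X_t(x)=\int_0^t\!\!\int\varphi_{s,z}(x)\,W(ds,dz),\qquad
\E X_t(x)X_t(y)=\int_0^tk(e^s(x-y))\,ds .
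\]
The covariance of $X=X_\infty$ is $-\log|x-y|$ plus a smooth function, and its
Fourier transform is comparable to $(1+|p|^2)^{-1}$. By the Feldman--H\'ajek
theorem, $X$ and $h$ therefore have equivalent laws on any relatively compact
disc in a conformal chart. We dilate the charts so that these discs have radius
$100$, and choose finitely many whose discs of radius $1/2$ cover $\Sigma$. All
local statements may then be proved for $X$.

We use the following known facts.
\begin{itemize}
\item The measures $(2t-X_t)e^{2X_t-2t}dx$ converge almost surely to a
nonatomic measure of full support \cite{drsv1}. Up to a constant it is the
limit (\ref{mu}) for $X$ \cite{drsv2,lac}, and we call it $\mu$ too. The mass of
a bounded open set has moments of all orders $q<1$, negative ones included
\cite{drsv1,drsv2}.
\item For each $n$, $\mu$ is $e^{2X_n-4n}$ times a copy of $\mu$ contracted by
$e^{-n}$. The copy is built from $X-X_n$ \cite{drsv1}.
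\item For $\beta>0$ put $R_t(x)=\beta+2t-X_t(x)$ and
\[
D^\beta_t(dx)=R_t(x)\,{\bf 1}\{\min\nolimits_{s\le t}R_s(x)>0\}\,e^{2X_t(x)-2t}dx .
\]
On bounded open sets these are uniformly integrable martingales. Their limit
$\mu^\beta$ is at most $\mu$, and almost surely it equals $\mu$ on $\D$ for all
large $\beta$ \cite{drsv1}.
\end{itemize}
As in \cite{drsv1}, we study the probability measure
$\Q_\beta=\P(d\omega)\mu^\beta(dx)/(\pi\beta)$ on fields with a root $x\in\D$.
What holds almost surely under every $\Q_\beta$ holds almost surely at
$\mu$-almost every point. Under $\Q_\beta$ the root is uniform. Given $x$, the
density on $\cF_t$ depends only on $(X_s(x))_{s\le t}$, and it makes $R=R(x)$ a
three-dimensional Bessel process started at $\beta$. The part of $W$ orthogonal
to $X_\cdot(x)$ keeps its law and is independent of $R$. This applies in
particular to the noise after time $n$ outside $B(x,e^{-n}/2)$. Standard facts
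on Bessel processes are taken from \cite{ry}.

\begin{lemma}\label{l1}
Put $\omega_n=1+\sup_{s\le n}e^{-(n-s)/2}|R_s-R_n|$. Under $\Q_\beta$, the
oscillation of $X_n$ on $B(x,e^{10-n})$ is at most $C(\omega_n+\zeta_n)$, and
\begin{equation}\label{spine}
\mu=\exp\big(2\beta-2R_n+O(\omega_n+\zeta_n)\big)\,\mu_n\quad\hbox{on }A_n(x),
\qquad n\ge0 .
\end{equation}
Here $\mu_n$ is a contracted copy of $\mu|_{A_0}$ with its $\P$-law, and the
family $(\zeta_n,\mu_n)_n$ is independent of $R$. The variables $\omega_n$,
$\zeta_n$ and $|\log\mu_n(A_n)|$ have exponential tails, uniformly in $n$ and
$\beta$.
\end{lemma}

\begin{proof}
Write
\[
X_n(y)-X_n(x)=\int_0^n\big(k(e^s(x-y))-1\big)\,dX_s(x)+Z_n(y),
\]
with $Z_n$ Gaussian and independent of $R$. For $|y-x|\le e^{10-n}$ the
integrand and its $s$-derivative are $O(e^{s-n})$. Integration by parts thus
bounds the integral by $C\omega_n$. We have $Z_n(x)=0$ and
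$\E|Z_n(y)-Z_n(y')|^2\le Ce^{2n}|y-y'|^2$. By the Dudley and Borell
inequalities, $\zeta_n=\sup|Z_n|$ has a uniform Gaussian tail. So does
$\omega_n$, since $R$ is the modulus of a Brownian motion. Finally
$2X_n(x)-4n=2\beta-2R_n$, and on $A_n(x)$ the field $X-X_n$ uses only noise
outside $B(x,e^{-n}/2)$.
\end{proof}

By Borel--Cantelli, $\log\mu(A_n)=-2R_n+O(\log n)$. Moreover
$R_n=n^{1/2+o(1)}$, by the Dvoretzky--Erd\H os test and the law of the iterated
logarithm. So at $\mu$-almost every point, for large $s$,
\begin{equation}\label{typ}
m_s=\exp\big(-s^{1/2+o(1)}\big),\qquad m_{s-1}\le s^Cm_{s+1}.
\end{equation}
Hence $\mu$ is an increasing limit of restrictions with bounded logarithmic
potential. In particular it charges no polar set, and
$\|v\|_{H^1}^2\le C(\cE(v)+\|v\|^2)$.

Define $s(M)=\sup\{s:m_s\ge M\}$. By (\ref{typ}), $s(M)=(\log1/M)^{2+o(1)}$ as
$M\to0$.

\paragraph{The return probability.}
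Let $v_s(x)$ be the average of $v$ over the circle of radius $e^{-s}$ about $x$.
For $s\ge0$ we have
\begin{equation}\label{circ}
|v_s(x)|\le(s/2\pi)^{1/2}\|\nabla v\|_{L^2(dx)}+C\|v\|_{H^1}.
\end{equation}
If $-\Delta v=u\mu$, Green's formula gives for $s<s'$
\begin{equation}\label{green}
|v_{s'}(x)-v_s(x)|=\frac1{2\pi}\Big|\int_s^{s'}\!dr\int_{B(x,e^{-r})}u\,d\mu\Big|
\le\|u\|\int_s^{s'}m_r(x)^{1/2}dr .
\end{equation}
So wherever (\ref{typ}) holds, $v\mapsto v_\infty(x)$ is a bounded functional on
the domain of $L$. It equals $v(x)$ quasi-everywhere, hence $\mu$-almost
everywhere. This gives the kernel $p_T(x,\cdot)\in L^2(\mu)$. By the spectral
theorem $p_T(x,x)$ decreases in $T$, and
\begin{equation}\label{var}
p_T(x,x)=\sup_g\frac{|e^{-TL/2}g(x)|^2}{\|g\|^2},\qquad
I_T:=\int_T^\infty e^{-t}p_t(x,x)\,dt
=e^{-T}\sup_g\frac{|e^{-TL/2}g(x)|^2}{\|g\|^2+\cE(g)} .
\end{equation}
We claim that for every $\ep>0$ and almost every $x$, for small $T$,
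\begin{equation}\label{sand}
(1-\ep)\,\frac{s(T^{1-\ep})}{2\pi}\le I_T\le(1+\ep)\,\frac{s(T^{1+\ep})}{2\pi}.
\end{equation}

For the upper bound let $\|g\|^2+\cE(g)=1$ and $v=e^{-TL/2}g$. Then
$\|Lv\|\le T^{-1/2}$. With $s=s(T^{1+\ep})$, (\ref{typ}) gives
$\int_s^\infty m_r^{1/2}dr=o(T^{1/2})$. Now apply (\ref{circ}) and
(\ref{green}).

For the lower bound it suffices, by Egorov's theorem, to treat a set $F$ on
which (\ref{typ}) holds uniformly. Take $T=2^{-j}$ and $M=j^2T$. By
Besicovitch's theorem we can cover $F$ with bounded overlap by balls
$B_i=B(x_i,e^{-s_i})$, where $x_i\in F$ and $s_i$ is the value of $s(M)$ at
$x_i$. There are at most $C/M$ balls, and $m_{s_i-1}(x_i)\le Mj^C$.

We use two functions equal to $1$ on $B_i$. The first is a standard cutoff
supported in $B(x_i,e^{1-s_i})$, for which $\cE(g)\le C$ and $\|g\|^2\le Mj^C$.
The second is $\min(1,s_i^{-1}\log_+|y-x_i|^{-1})$, for which
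$\cE(g)\le2\pi/s_i$ and $\|g\|^2\le C/s_i^2$. In both cases
$\|g-e^{-TL/2}g\|^2\le T\cE(g)\le CT$. So $e^{-TL/2}g\ge1-\delta$ on $B_i$,
except on a set of mass $CT/\delta^2$. The total exceptional mass is
$C/(\delta j)^2$, which is summable in $j$.

For almost every $x\in F$ and all large $j$, (\ref{var}) now gives
\[
p_T(x,x)\ge(Tj^C)^{-1},\qquad I_T\ge(1-3\delta)\,s_i/2\pi\qquad(x\in B_i).
\]
Since $m_{s_i}(x)\le m_{s_i-1}(x_i)<T^{1-\ep}$, the value of $s(T^{1-\ep})$ at
$x$ is at most $s_i$. Monotonicity extends these bounds to all $T$. This proves
(\ref{sand}) and the lower bound on $p_T$.

As $I_T\to\infty$, we have $I_T\sim\int_T^1p_t(x,x)dt$. Also
$Tp_T(x,x)\le CI_{T/2}$. This proves (\ref{t1a}).

Finally let $\ell_\lambda$ be the last time at which $R=\lambda$. By
(\ref{spine}), for large $\lambda$,
\[
\ell_{(1-\ep)\lambda}-2\le s(e^{-2\lambda})\le\ell_{(1+\ep)\lambda}.
\]
By Williams' time reversal, $\ell_\lambda/\lambda^2$ converges in law to
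$\xi^{-2}$ from any starting point. The convergence therefore persists after
conditioning on $\cF_n$ and $x$. Hence it holds under every law absolutely
continuous with respect to $\Q_\beta$. Letting $\beta\to\infty$, it holds in each
chart under the joint law of $(h,x)$. Taking $\lambda=\frac12\log1/T$ in
(\ref{sand}) gives (\ref{t1b}). \qed

\section{Spectrum for $c=1$}

We exclude in turn absolutely continuous spectrum, eigenvalues and gaps.

\subsection{Absence of absolutely continuous spectrum}

Let $v$ belong to the absolutely continuous subspace, with a spectral density
that is at most $1$ and is supported in a bounded interval $[0,\Lambda]$.
Multiples of such vectors are dense in that subspace, so it suffices to show
that $v=0$. Put $v^\tau=e^{i\tau L}v$ and $u^\tau=Lv^\tau$. On the spectral
subspace of $[0,\Lambda]$, the maps $v\mapsto Lv\in L^2(\mu)$ and
$v\mapsto v\in H^1$ are bounded. For bounded functionals $\ell,\ell'$ on this
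subspace, Plancherel's theorem gives Rosenblum's inequality
\cite[\S XI.3]{rs}
\begin{equation}\label{ros}
\int|\ell(v^\tau)|\,|\ell'(v^\tau)|\,d\tau\le2\pi\|\ell\|\,\|\ell'\| .
\end{equation}
For a real Lipschitz function $\theta$ define the total flux
\[
\Phi(\theta)=\int\Big|\im\!\int\theta\,v^\tau\,\overline{u^\tau}\,d\mu\Big|\,d\tau .
\]
It is subadditive in $\theta$. The total variation of
$\tau\mapsto\int\theta|v^\tau|^2d\mu$ equals $2\Phi(\theta)$.

\begin{lemma}\label{l2}
Let $0\le\theta\le1$ be supported in $\D$, with Lipschitz constant at most
$10e^s$, $s\ge1$, and with $\mu(\supp\theta)\le m$. Then
\[
\Phi(\theta)\le Cm^{1/2}(s+|\log m|).
\]
If $\theta$ is supported in a single ball of radius $e^{-s}$, then
\[
\Phi(\theta)\le Cm^{1/2}(s^{1/2}+|\log m|).
\]
The constant $C$ depends only on $\mu$, $\Lambda$ and the chart.
\end{lemma}

\begin{proof}
Put $G_a(x)=(2\pi)^{-1}\int_a^\infty k(e^rx)dr$. Then $-\Delta G_a=\delta_0-q_a$,
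where $q_a=e^{2a}q(e^a\cdot)$ and $q$ is smooth, supported in $\D$ and of
integral one. Dropping $\tau$, we have $v=q_a*v+G_a*(u\mu)$, and
\begin{equation}\label{flux}
\im\!\int\theta v\bar u\,d\mu=\im\!\int\theta\,(q_a*v)\,\bar u\,d\mu
+\frac1{2i}\iint(\theta(x)-\theta(y))\,G_a(x-y)\,\bar u(x)u(y)\,d\mu\,d\mu .
\end{equation}
To justify this, write the left side as
$\im\int\nabla(\theta v)\cdot\nabla\bar v\,dx$. The identity is clear when $v$
and $u\mu$ are mollified. It passes to the limit because the last kernel is
continuous.

Take $a=0$ for the first bound and $a=s$ for the second. In both cases $\theta$
lives on a ball of radius $e^{-a}$. Rescale this ball to unit size, multiply
$q_a*v$ by a smooth cutoff, and expand in a Fourier series. By (\ref{circ}),
the coefficient of index $j\in{\mathbb Z}^2$ is a functional of $v$ of norm at
most $C(1+a)^{1/2}(1+|j|)^{-3}$. By (\ref{ros}), the first term of (\ref{flux})
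contributes at most $C(1+a)^{1/2}m^{1/2}$ to $\Phi$.

In the second term use
$k(e^r(x-y))=\int\varphi_{r,z}(x)\varphi_{r,z}(y)dz$. By (\ref{ros}), for any
constants $c_z$, the layer $r$ contributes at most
\[
C\int_{|z|\le2}\|(\theta-c_z)\varphi_{r,z}\|\,\|\varphi_{r,z}\|\,dz .
\]
Apply Cauchy--Schwarz and $\int\varphi_{r,z}(x)^2dz=1$. The choice $c_z=0$ gives
$Cm^{1/2}$, and the choice $c_z=\theta(z)$ gives $Ce^{s-r}$. It remains to
integrate the smaller of the two over $r\ge a$.
\end{proof}

Let $t$ run through the numbers $2^{64j}$. Put $\ep=1/128$ and
\[
\cT_t=\{x\in B(0,1/2):\ m_{t+1}(x)\ge t^{-1-\ep}\}.
\]
We next show that little flux can enter these sets.

\begin{lemma}\label{l3}
Almost surely, for all large $t$, there are finitely many functions $\theta$ as
in Lemma \ref{l2}, each with its own $s$, whose maximum is $1$ on $\cT_t$. The
masses of their supports add up to at most $t^{-1/16+o(1)}$. Their bounds from
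Lemma \ref{l2} add up to at most $t^{-1/256+o(1)}$.
\end{lemma}

\begin{proof}
Put $r=t^{1/64}$ and $r'=t^{1/8}$. Call an interval of depths $[a,b]$ {\it
heavy} at $x$ if $m_a(x)-m_b(x)\ge t^{-3}$. We first show that almost surely,
for large $t$, for $a\in\{r'/4,t\}$ and for all dyadic $s\in[2r',t]$,
\begin{align}
\mu\{x\in\D:\ [a-2,\infty]\hbox{ is heavy}\}&\le t^{o(1)}a^{-1/2},\label{h1}\\
\mu\{x\in\D:\ [r-2,\tfrac{r'}4+2],\ [\tfrac s2-2,s+2],\ [t-2,\infty]
\hbox{ are heavy}\}&\le t^{o(1)}(rst)^{-1/2}.\label{h2}
\end{align}
Fix $\beta$. By Lemma \ref{l1}, outside an event of $\Q_\beta$-probability
$t^{-10}$ we have $\mu(A_n)\le e^{-2R_n}(tn)^C$ for all $n\ge1$. A heavy
interval contains an $n$ with $\mu(A_n)\ge t^{-3}n^{-2}/2$, and then
$R_n\le C\log(tn)$. For $n\le n'$ and $\lambda\ge1$,
\[
\Q_\beta(R_{n'}\le\lambda\mid R_n)\le C\lambda^3(1+n'-n)^{-3/2}.
\]
Summing over $n\ge a-2$ bounds the probability of the event in (\ref{h1}) by
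$t^{o(1)}a^{-1/2}$. For (\ref{h2}) let $n_1,n_2,n_3$ lie in the three intervals,
so that $n_2-n_1\ge s/8$. Up to powers of $\log t$, the sum over $n_1$ gives
$r^{-1/2}$ and the sum over $n_3$ gives $(1+(t-n_2)_+)^{-1/2}$. The remaining
sum is
\[
s^{-3/2}\sum_{n_2}(1+(t-n_2)_+)^{-1/2}\le C(st)^{-1/2}.
\]
Markov's inequality and Borel--Cantelli give (\ref{h1}) and (\ref{h2}) for every
$\mu^\beta$, hence for $\mu$.

Choose a maximal $e^{-t-1}$-separated subset $\{x_i\}$ of $\cT_t$. The balls
$B_i=B(x_i,e^{-t})$ have bounded overlap and mass at least $t^{-1-\ep}$. So
there are $O(t^{1+\ep})$ of them. We assign a depth $s_i$ to each $x_i$ as
follows.
\begin{itemize}
\item[(A)] If no dyadic interval $[s/2,s]\subset[r',t]$ is heavy at $x_i$, then
$s_i=r'$.
\item[(B)] If (A) does not apply and $[r,r'/4]$ is not heavy, then $s_i=r$.
\item[(C)] Otherwise $s_i$ is the largest dyadic $s\le t$ with $[s/2,s]$ heavy.
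\end{itemize}
Let $\theta_i$ be a cutoff equal to $1$ on $B(x_i,e^{-s_i-1})$ and supported in
$B(x_i,e^{-s_i})$. In cases (A) and (C) we have $m_{s_i}(x_i)\le2\mu(B_i)$.

Replace the cutoffs of type (A) by their maximum. By (\ref{h1}) its support has
mass at most $t^{-1/2+o(1)}$. Its flux bound is $t^{1/8-1/4+o(1)}$.

Do the same for type (B). The annuli between depths $r$ and $r'/4$ have total
mass $O(t^{\ep-2})$. At every point of $B(x_i,e^{-r'/4})$ the interval
$[r'/4-2,\infty]$ is heavy. So the support has mass at most $t^{-1/16+o(1)}$,
and the flux bound is $t^{1/64-1/32+o(1)}$.

For type (C) with $s_i=s$, every $y\in B_i$ lies in the set (\ref{h2}). This is
clear except for the middle interval when $s=t$. In that case, if
$|y-x_i|\le2e^{-t-1}$, the heavy annulus about $x_i$ is farther than $e^{-t-2}$
from $y$. If not, the mass in $B(x_i,e^{-t-1})$ lies at distance between
$e^{-t-1}$ and $2e^{-t}$ from $y$. Either way the middle interval is heavy at
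$y$. We keep these cutoffs separate and use the second bound of Lemma \ref{l2}.
The sum is at most
\[
t^{o(1)}s^{1/2}\sum_i\mu(B_i)^{1/2}
\le t^{o(1)}s^{1/2}\,t^{(1+\ep)/2}\sum_i\mu(B_i)
\le t^{\ep/2+o(1)}r^{-1/2}=t^{-1/256+o(1)} .
\]
There are only $O(\log t)$ values of $s$.
\end{proof}

Collect the functions of Lemma \ref{l3} for $t_0\le t\le t_1$, and list them as
$\theta_1,\theta_2,\dots$ in order of increasing $s$. The increment
$(\theta_j-\max_{i<j}\theta_i)_+$ is supported in $\supp\theta_j$, and its
Lipschitz constant is still $O(e^{s_j})$. So it obeys the same flux bound as
$\theta_j$, up to a constant. The increments add up to
$\Theta=\max_j\theta_j$. Hence both $\Phi(\Theta)$ and $\mu(\supp\Theta)$ tend
to zero as $t_0\to\infty$, uniformly in $t_1$. It follows that
\begin{equation}\label{tight}
\sup_\tau\int_{\bigcup_{t\ge t_0}\cT_t}|v^\tau|^2d\mu\to0\qquad(t_0\to\infty).
\end{equation}

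Let $\nu$ be the restriction of $\mu$ to
$B(0,1/2)\setminus\bigcup_{t\ge t_0}\cT_t$. Apply Lemma \ref{l3} also to the
sequences $t=2^{64j+i}$, $0\le i<64$, with $r$ and $r'$ rounded to powers of
two; its proof is unchanged. We may thus let $t$ run through all powers of two
in (\ref{tight}) and in the definition of $\nu$. Then
$\nu(B(x,e^{-s}))\le Cs^{-1-\ep}$ for all $x$ and all large $s$. By Schur's
test, the kernel of $(1-\Delta)^{-1}$ is a norm limit of bounded kernels on
$L^2(\nu)$. So $H^1\to L^2(\nu)$ is compact.

By the Riemann--Lebesgue lemma $v^\tau\to0$ weakly in $H^1$ as $\tau\to\infty$.
Thus $\int|v^\tau|^2d\nu\to0$. Combining this with (\ref{tight}) and summing
over charts, we get $\|v\|=\|v^\tau\|\to0$. Hence $v=0$.

\subsection{Resonances}

A {\it local solution} of energy $E$ in an open disc $U\subset\D$ is a function
$f\in H^1(U)\cap L^2(U,\mu)$ with $-\Delta f=Ef\mu$ as distributions. By density
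\cite[\S6.1]{fot}, this equation can be tested against any compactly supported
$g\in H^1\cap L^2(\mu)$. We may take $f$ real.

\begin{lemma}\label{l4}
Fix $E>0$. Almost surely every local solution of energy $E$, in every disc,
vanishes $\mu$-almost everywhere.
\end{lemma}

The proof occupies this subsection. We find about $n^{1/2}$ pieces of volume
$1/n$ behind necks of length of order $n$. Each resonates with $E$ with
probability of order $n^{-1/2}$, and a resonance forces $f$ to be small at the
mouth of the neck.

\paragraph{Step 1: traps.}
Let $\beta$ be large. Call $x\in\D$ a {\it $\beta$-trap} if $R(x)$ hits $1$, the
integer part $j$ of the hitting time $\tau_1$ lies in $[\beta^2,2\beta^2]$, and
the following hold.
\begin{itemize}
\item[(T1)] $\mu(A_i(x))\le Ke^{2\beta}\exp(-|i-j|^{1/3})$ for all $i\ge0$.
\item[(T2)] The set $S'$ of $y\in A_j(x)$ with
$\int_{A_j}\log_+(e^{-j}/|y-y'|)\,\mu(dy')\le Ke^{2\beta}$ has mass at least
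$e^{2\beta}/K$.
\item[(T3)] $\int_{2<|y-x|\le e^{10}}\big(1+\log^2(|y-x|-2)\big)\,\mu(dy)\le K$.
\end{itemize}
We claim that for a suitable constant $K$ and all large $\beta$,
\begin{equation}\label{trap}
\Q_\beta(x\hbox{ is a $\beta$-trap})\ge c/\beta,\qquad
\Q_\beta(R\hbox{ hits }1)=1/\beta .
\end{equation}

The second formula is classical. Conditioned on hitting $1$, $R$ is a Brownian
motion until $\tau_1$, so $j\in[\beta^2,2\beta^2]$ with probability bounded
below. By Williams' theorem, $R_{\tau_1-s}-1$ is a Bessel process from $0$ run
until a last passage time. Also $R_{\tau_1+s}$ is a Bessel process from $1$.
Recall that the $\zeta_i$ and $\mu_i$ are independent of $R$. So for large $K'$,
with conditional probability as close to one as we wish, uniformly in $\beta$,
we have $R_j\le K'$ and, for all $i$,
\[
R_i\ge|i-j|^{2/5}-K',\qquad
\omega_i+\zeta_i+|\log\mu_i(A_i)|\le K'\log(2+|i-j|).
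\]
Then (\ref{spine}) gives (T1). It also gives (T2) with high probability, because
the potential of $\mu_j$ is finite almost everywhere by (\ref{typ}). The
integral in (T3) is independent of $R$ and has its $\P$-law. By Fubini's theorem
it is finite for Lebesgue-almost every $x$, hence almost surely for fixed $x$ by
stationarity. This proves (\ref{trap}).

\paragraph{Step 2: tuning a trap.}
Fix a constant $C_0$ and a small threshold $\alpha>0$. Below, $n$ is large in
terms of these. Constants may depend on $E$ and $C_0$, but not on $\alpha$ or
$n$. Condition on $\cF_n$ and consider a point $z$ such that
\begin{equation}\label{adm}
a:=2n-X_n(z)\in[\sqrt n/C_0,\,C_0\sqrt n],\qquad
\mathop{\rm osc}_{B(z,e^{10-n})}X_n\le C_0 .
\end{equation}
Let $N$ be a multiple of $\int_n^{n+1}\int_{B(z,2e^{-n})}e^sW(ds,dw)$. Its
covariance with $X_{n+1}-X_n$ is constant on $B(z,\frac32e^{-n})$ and zero
outside $B(z,3e^{-n})$. So, with the right multiple,
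\[
X_{n+1}-X_n=Nb+Y .
\]
Here $N$ is a Gaussian variable of fixed variance and $Y$ is independent of $N$.
The deterministic function $0\le b\le1$ equals $1$ on the first ball and $0$
outside the second. Fix $C_1$ such that $|Y|\le C_1$ on $B(z,e^{10-n})$ with
probability at least $1/2$, and work on this event.

Let $\mu_z$ be the copy of $\mu$ built from $X-X_{n+1}$, magnified by $e^{n+1}$
about $z$. Up to this magnification, $\mu=e^{-2a+O(1)}e^{2Nb}\mu_z$ on
$B(z,e^{10-n})$. Put $\beta'=a-\frac12\log n$, so that $e^{2\beta'-2a}=1/n$.
Suppose that $x$ is a $\beta'$-trap of $\mu_z$. In the original coordinates put
\[
S=B(x,2e^{-n-1}),\qquad s=n^{1/4},\qquad B=\{y:|y-x|<e^{-s}\}.
\]
We have $b=1$ on $S$. So $\nu:=\mu|_S=\sigma\nu_0$, where $\sigma=e^{2N}$ and
$\nu_0$ does not involve $N$. By (T1) and (T2), $\nu_0(S)\asymp1/n$.

Let $J$ be the closed restriction operator from $H^1_0(B)$, with the Dirichlet
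norm, to $L^2(\nu)$. Let $\Gamma=JJ^*$ be the Green operator, and let $\Gamma_0$
be the same operator for $\nu_0$. Let $\rho$ be the spectral measure of
$\Gamma_0$ at the constant function $1$. We claim that
\begin{equation}\label{rho}
\rho([C^{-1},C])\ge c/n .
\end{equation}
Let $P_\kappa$ be the spectral projection of $\Gamma_0$ on $[0,\kappa]$. In this
paragraph norms and products refer to $\nu_0$. Since $S$ has capacity $O(1/n)$
in $B$, we have $\langle\chi,\Gamma_0\chi\rangle\ge cn\langle\chi,1\rangle^2$.
Taking $\chi=P_\kappa1$ gives $\rho([0,\kappa])\le C\kappa/n$. In the other
direction, (T2) and $j\asymp n$ show that $\chi={\bf 1}_{S'}$ has Green energy
$O(1/n)$. So $\|(1-P_\kappa)\chi\|^2\le C/(\kappa n)$, and
\[
c/n\le\langle1,\chi\rangle\le
Cn^{-1/2}\big(\rho([0,\kappa])^{1/2}+(\kappa n)^{-1/2}\big).
\]
Using the second estimate with $\kappa$ large and the first with $\kappa$ small
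proves (\ref{rho}).

With $\eta=n^{-2}$, define the response of the trap by
\[
\Psi(\sigma)=\big\langle1,\big((1-E\Gamma)^2+\eta^2\big)^{-1}1\big\rangle_\nu
=\sigma\int\frac{\rho(d\kappa)}{(1-E\sigma\kappa)^2+\eta^2}.
\]
Let $\tilde\rho$ be the image of $\rho|_{[C^{-1},C]}$ under
$\kappa\mapsto1/(E\kappa)$. It lives on a fixed compact interval
$I\subset(0,\infty)$ and has mass $m\asymp1/n$. For $\sigma$ in a fixed
neighbourhood of $I$,
\[
\Psi(\sigma)\ge c\,\tilde\Psi(\sigma),\qquad
\tilde\Psi(\sigma)=\int\frac{\tilde\rho(d\lambda)}{(\lambda-\sigma)^2+\eta^2}.
\]
Put $\alpha'=\alpha/c$ and cut $I$ into intervals of length $\eta$. Those of
mass below $2\alpha'\eta^2$ carry total mass $o(1/n)$. The others lie in the set
$\{\tilde\Psi\ge\alpha'\}$. Consider a component of this set that contains one
of them. Let it have length $l\ge\eta$ and mass $p$. At its endpoint,
$\alpha'=\tilde\Psi\ge p/(2l^2)$. So these components have total length at least
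$\sum(p/2\alpha')^{1/2}\ge(m/4\alpha')^{1/2}$. They lie within $o(1)$ of $I$.

We can therefore choose, without looking at $N$, a set of values of $\sigma$ on
which $\Psi\ge\alpha$ and $|N|\le C$, and whose probability is exactly
$c(\alpha n)^{-1/2}$. For definiteness, take the leftmost part of the set just
found. Call the trap {\it resonant} if $|Y|\le C_1$ as above and $\sigma$ falls
in this set.

\paragraph{Step 3: counting resonant traps.}
Given $s_0$, call $z$ {\it good} if
\[
\mu\big(B(z,e^{-r})\setminus B(z,e^{8-n})\big)\le\exp(-r^{1/4})
\qquad\hbox{for all }r\in[s_0,n],
\]
and {\it bad} otherwise. Define
\[
Z_z=e^{-2\beta'}\mu_z^{\beta'}\{x\in\D:\ x\hbox{ is a resonant trap}\}.
\]
By (T1), $Z_z\le C$. By (\ref{trap}), Step 2 and $e^{-2\beta'}=ne^{-2a}$,
\begin{equation}\label{first}
\E[Z_z\mid\cF_n]\ge c\,\alpha^{-1/2}\sqrt n\,e^{-2a},\qquad
\E[Z_z;\,z\hbox{ bad}\mid\cF_n]\le C\alpha^{-1/2}\sqrt n\,e^{-2a}\,
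\P(z\hbox{ bad}\mid\cF_n).
\end{equation}
For the second bound, keep only the conditions that $R$ hits $1$ and that
$\sigma$ falls in its prescribed set. Given $\cF_n$, badness depends only on the
noise outside $B(z,e^{7-n})$. It is therefore independent of $N$ and of the
Bessel process of the copy.

Now fix $\beta$, and let $x_0$ be the root under $\Q_\beta$. Let $\cG$ be the
$\cF_n$-measurable set of $z\in\D$ that satisfy (\ref{adm}) and
$\P(z\hbox{ bad}\mid\cF_n)\le\ep'$. Partition $\D$ by a square grid into cells
$O$ of diameter at most $\delta$. On $\cG$ the density of $D^\beta_n$ is at most
$Ce^{2n}\sqrt n\,e^{-2a}$. By averaging over translations, there is for each $O$
an $\cF_n$-measurable translate of the lattice $e^{12-n}{\mathbb Z}^2$ whose
points in $\cG\cap O$ satisfy
\[
\Lambda_O:=\sum_z\E[Z_z\mid\cF_n]\ge c\,\alpha^{-1/2}D^\beta_n(\cG\cap O).
\]
The $Z_z$ are bounded and conditionally independent. By Chebyshev's inequality,
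$\sum Z_z>\Lambda_O/2$ except with probability $C/\Lambda_O$. By (\ref{first})
and Markov's inequality, the bad points contribute less than $\Lambda_O/2$
except with probability $C\ep'$. Say that $O$ {\it fails} if $Z_z=0$ at all its
good lattice points. Then
\[
\P(O\hbox{ fails}\mid\cF_n)\le C\alpha^{1/2}/D^\beta_n(\cG\cap O)+C\ep' .
\]
Since $D^\beta_n(O)\to\mu^\beta(O)$ in $L^1$, summing over cells gives
\begin{equation}\label{fail}
\Q_\beta(\hbox{the cell of $x_0$ fails})\le
\Q_\beta(x_0\notin\cG)+C\ep'+C_\delta\,\alpha^{1/2}+o(1).
\end{equation}

Given $\ep_0>0$, we choose the parameters in the following order.
\begin{itemize}
\item By Lemma \ref{l1} and Bessel scaling, choose $C_0$ so that (\ref{adm})
fails at $x_0$ with probability at most $\ep_0$.
\item Choose $\ep'$ with $C\ep'\le\ep_0$.
\item The $\Q_\beta$-mean of $\P(z\hbox{ bad}\mid\cF_n)$ at $z=x_0$ equals
$\Q_\beta(x_0\hbox{ bad})$, as badness uses only noise away from the root. By
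(\ref{typ}) this tends to zero as $s_0\to\infty$, uniformly in $n$. Choose $s_0$
so that $\Q_\beta(x_0\notin\cG)\le2\ep_0$.
\item For each $\delta$, choose $\alpha$ with $C_\delta\alpha^{1/2}\le\ep_0$.
\end{itemize}
By (\ref{fail}) and Fatou's lemma, the following event has probability at least
$1-4\ep_0$:
\begin{quote}
$(*)$ For some $\alpha>0$ and infinitely many $n$, there is a resonant trap
attached to a good point and lying within $2\delta$ of $x_0$.
\end{quote}
These events decrease as $\delta\downarrow0$, and $s_0$ does not depend on
$\delta$. So with probability at least $1-4\ep_0$, $(*)$ holds for all $\delta$.

\paragraph{Step 4: the solution vanishes.}
The rest is deterministic. Let $f$ be a local solution near $x_0$, and let $x$
be a trap as in $(*)$. Let $H$ be the harmonic extension of $f$ from
$\partial B$ to $B$. Then $H(x)=f_s(x)$, and $H=H(x)+O(e^{s-n})$ on $S$. Put
\[
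\chi=\big((1-E\Gamma)^2+\eta^2\big)^{-1}1,\qquad g=J^*\chi .
\]
In $L^2(\nu)$ we have $\langle1,\chi\rangle=\Psi$,
$\|(1-E\Gamma)\chi\|\le\Psi^{1/2}$ and $\|\chi\|\le\Psi^{1/2}/\eta$.

On $S$ we have $g=\Gamma\chi$. Off $S$, $g$ is the Green potential of $\chi\nu$,
so $|g(y)|\le C\|\chi\|\log(1/{\rm dist}(y,S))$. By (T3) and goodness, the norm
of $g$ in $L^2(B\setminus S,\mu)$ is at most $\|\chi\|\exp(-cn^{1/16})$. We may
therefore test the equation against $g$. Since
$\int\nabla f\cdot\nabla g\,dx=\langle f-H,\chi\rangle_\nu$, this gives
\[
\langle f,(1-E\Gamma)\chi\rangle_\nu
=\langle H,\chi\rangle_\nu+E\int_{B\setminus S}fg\,d\mu .
\]
Dividing by $\Psi^{1/2}\ge\alpha^{1/2}$, we obtain
\[
\alpha^{1/2}|f_s(x)|\le\|f\|_{L^2(S,\mu)}+O\big(n^2\exp(-cn^{1/16})\big).
\]
The right side tends to zero, because $\mu(S)=O(1/n)$. So $f_s(x)\to0$ along the
sequence in $(*)$.

For $s_0+1\le r\le s$, goodness gives
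$m_r(x)\le\exp(-(r-1)^{1/4})+O(1/n)$. As $sn^{-1/2}\to0$, (\ref{green}) yields
for each fixed large $r$
\[
\limsup_n|f_r(x)|\le E\,\|f\|_{L^2(U,\mu)}\int_r^\infty
\exp\big(-\tfrac12(r'-1)^{1/4}\big)\,dr' .
\]
The circle average $f_r$ is a continuous function of its centre. Letting
$\delta\to0$, we get the same bound for $|f_r(x_0)|$. Hence $f_r(x_0)\to0$ as
$r\to\infty$. Since $\ep_0$ and $\beta$ were arbitrary, almost surely this holds
at $\mu$-almost every $x_0$, for all local solutions at once. This proves Lemma
\ref{l4}. \qed

\subsection{Absence of eigenvalues and of gaps}

Take a countable base of small discs in $\Sigma$. For such a disc $U$ let
$\cN_U$ be the set of $E>0$ for which $U$ carries a local solution that is
nonzero in $L^2(U,\mu)$. This set depends only on $\mu|_U$. It is the projection
of a Borel set, hence universally measurable jointly with $\mu$. By Lemma
\ref{l4} and Fubini's theorem, it almost surely has Lebesgue measure zero.

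To remove this null set we use spectral averaging, following the method of
Combes and Hislop \cite{ch}. Let $U,U'$ have disjoint closures. Let
$0\le\psi\le1$ be smooth, equal to $1$ on $U$ and to $0$ on $U'$. Fix
$\chi\in C_c(U)$. For real $\sigma$ let $\rho_\sigma$ be the spectral measure of
$\chi$ for the Laplacian of $e^{\sigma\psi}\mu$.

Let $0<\arg z<1/2$ and $0\le\im\sigma\le1$. Then $\im(ze^{\sigma\psi})$ is
bounded below by a positive constant. By the Lax--Milgram lemma, the equation
\[
\cE(w,g)-z\int e^{\sigma\psi}w\bar g\,d\mu=\int\chi\bar g\,d\mu
\qquad\hbox{for all $g$ in the form domain}
\]
has a unique solution $w$, analytic in $\sigma$. Put
$F(\sigma)=\int w\bar\chi\,d\mu$. Taking $g=w$ gives
\[
\im F(\sigma)=\int\im(ze^{\sigma\psi})\,|w|^2d\mu\ge0 .
\]
At $\sigma=i/2$ this is at least $c|z|\,|F|^2/\|\chi\|^2$. Hence
$|F(i/2)|\le C\|\chi\|^2/|z|$. For real $\sigma$ we have
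$F=e^{-2\sigma}\int\rho_\sigma(d\lambda)/(\lambda-z)$. Poisson's formula for the
nonnegative harmonic function $\im F$ on the rectangle $[-2,2]\times[0,1]$ now
gives
\[
\int_{-1}^1d\sigma\ \im\!\int\frac{\rho_\sigma(d\lambda)}{\lambda-z}
\le C\,\im F(i/2)\le\frac{C\|\chi\|^2}{|z|}.
\]
So $\int_{-1}^1\rho_\sigma\,d\sigma$ is absolutely continuous on $(0,\infty)$.

The set $\cN_{U'}$ does not change with $\sigma$. Hence there is a deterministic
$\sigma$ with $\rho_\sigma(\cN_{U'})=0$ almost surely. The measure
$e^{\sigma\psi}\mu$ comes from the Cameron--Martin shift $h+\sigma\psi/2$, so
its law is equivalent to that of $\mu$. Thus almost surely $\rho_0(\cN_{U'})=0$,
for all pairs $U,U'$ and all $\chi$ in a countable dense set.

Suppose $f$ is an eigenfunction with eigenvalue $E>0$. As $\mu$ has no atoms,
$f$ is nonzero on two discs $U,U'$ with disjoint closures. Then $E\in\cN_{U'}$,
while $\rho_0(\{E\})>0$ for some $\chi$. This is a contradiction. The kernel of
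$L$ consists of the constants.

Finally, suppose that an interval of $(0,\infty)$ lies in the resolvent set. For
$E$ in this interval, $(L-E)^{-1}{\bf 1}_U$ is a local solution in $U'$. So
$\langle(L-E)^{-1}{\bf 1}_U,{\bf 1}_{U'}\rangle=0$ for almost every such $E$. By
analytic continuation the same holds for all $E<0$. But as $E\uparrow0$,
\[
-E\,\langle(L-E)^{-1}{\bf 1}_U,{\bf 1}_{U'}\rangle\to
\mu(U)\mu(U')/\mu(\Sigma)>0 .
\]
So the spectrum is $[0,\infty)$, and Theorem \ref{t2} is proved. \qed

\section{Discussion}

We have proved the value $d_s=2$ of \cite{abnrw} at $c=1$, with no scaling
assumption, for the return probability at a typical point. It cannot be
formulated in terms of the average over points. By Theorem \ref{t2} the operator
$e^{-TL}$ is not compact, so $\int p_T(x,x)\,\mu(dx)=\infty$ for every $T$ and
almost every geometry. Both theorems are insensitive to rescaling $\mu$ by a
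random constant and to an absolutely continuous change of law. They therefore
also hold at fixed volume, for $V\mu/\mu(\Sigma)$ with any integrable weight.

The growth $\log^2T$ in (\ref{t1b}) is a pointwise counterpart of the law
$\langle X^2\rangle_V\sim\log^2V$ used in \cite{abnrw}. Its origin is visible in
(\ref{sand}). The integrated return probability is $1/2\pi$ times the conformal
depth at which the enclosed volume drops to $T$. For $c<1$ the logarithm of this
volume has a drift, and the depth is of order $\log1/T$. At $c=1$ the drift
vanishes, and the depth becomes the last passage time of a Bessel process. Its
coefficient remains random and has infinite mean.

For $c<1$ the spectrum is discrete, and we add nothing to the results of
\cite{bw,bk}. At $c=1$ no change of normalization can produce a Weyl law for the
eigenvalues, as was asked in \cite{bw}, because there are no positive
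eigenvalues to count.

Finally we comment on other geometries. The arguments of Sections 3.2 and 3.3
use only the local law of the field, smooth shifts, and the fact that the
resolvent couples disjoint discs. They apply in a bounded planar domain with
Dirichlet conditions, the setting of \cite{wong}. There too the spectrum is
$[0,\infty)$, and there are no eigenvalues at all. We have not estimated the
flux towards a boundary, so we do not exclude absolutely continuous spectrum in
that case. Nor have we treated the sphere with Liouville insertions, near which
the field is not equivalent to $X$. It would be interesting to find the
Hausdorff dimension of the spectral measures, and the rate at which a wave
packet escapes into the necks.

\end{document}
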